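\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Arthur packets of complex reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Arthur packets of all complex connected reductive groups, with their internal parametrization. For classical groups, Moeglin and Renard showed that they come from unipotent packets by an irreducible parabolic induction. We prove this for every group and every parameter outside an explicit list in types $G_2,F_4,E_6,E_7,E_8$. For each parameter on the list the statement is false, and we give the decomposition. We deduce a classification of the representations of Arthur type.
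\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a complex connected reductive group with dual group $\hat G$. Let $\psi:\C^\times\times\SL_2(\C)\to\hat G$ be an Arthur parameter, and $A(\psi)$ the component group of its centralizer. To each irreducible representation $\eta$ of $A(\psi)$, Adams, Barbasch and Vogan \cite{ABV} attach a semisimple representation $X_{\psi,\eta}$ of $G$. The constituents of these representations form the packet $\Pi(\psi)$. Our aim is to decompose $X_{\psi,\eta}$ for all $G$, $\psi$ and $\eta$.

For symplectic and special orthogonal groups, and with Arthur's definition of the packets, this was done by Moeglin and Renard \cite[Theorems 6.12 and 10.1]{MR}, using an irreducibility theorem of Barbasch \cite{Ba}. The non-zero $X_{\psi,\eta}$ are irreducible and pairwise inequivalent. They are induced from the unipotent representations of Barbasch and Vogan \cite{BV}, and are indexed by the characters of a Lusztig quotient. For arbitrary real reductive groups, Adams, Ionov, Mason-Brown and Vogan \cite{AIMV} recently proved that every packet is obtained by induction from a unipotent packet, and deduced that its members are unitary. This leaves the problem of decomposing the induced representations.

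We solve this problem for all complex groups. The answer depends only on the integral root system, which may be assumed irreducible. The theorem of Moeglin and Renard then holds if and only if $\psi$ is not one of the \emph{exceptional} parameters of Definition \ref{exc} (Theorem \ref{main}). There is one exceptional parameter in type $G_2$, one in type $E_6$, three in type $F_4$, and there are explicit infinite families in types $E_7$ and $E_8$. The first example is $G_2(\C)$: if we induce the character $\det/|\det|$ from the Levi subgroup $\mathrm{GL}_2$ with long roots, we obtain a sum of two irreducible representations, although $A(\psi)$ is trivial. For exceptional parameters, the multiplicities in the packet are Kostka numbers for $\fS_3$, $\fS_4$ or $\fS_5$ (Theorem \ref{dec}). Each $X_{\psi,\eta}$ is still multiplicity free, but in types $F_4$ and $E_8$ two of them can share a constituent. Finally, the packets that are maximal for inclusion are pairwise disjoint and are never exceptional (Theorem \ref{inter}). This lists each representation of Arthur type exactly once.

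The method uses several earlier ideas. Induced representations are studied as bimodules over Dixmier algebras, following Vogan \cite{Vo}, in the form developed by Losev, Mason-Brown and Matvieievskyi \cite{LMBM}. Lemma \ref{rig} adapts an argument from Losev's orbit method \cite[\S5]{Lo2}; it gives in particular a uniform proof of irreducibility in classical types. The raising of parameters generalizes the operation $\psi\mapsto\psi_{sp}$ of \cite[\S12.5]{MR}; for nilpotent orbits it appears in \cite{JLS,FJLS}. The geometry of the special pieces involved is studied in \cite{JLSY}. Reducible representations in Arthur packets of split $G_2$ were observed by Gan and Gurevich \cite{GG}.

Sections 2 and 3 fix notation and recall the definition of the packets. The fourth section states the results. The fifth identifies the unipotent packets, with their parametrization, with those of Barbasch and Vogan. The sixth section turns the problem into one about three finite groups $K\subset K'\subset S$, and the seventh proves two lemmas that bound $S$. The eighth computes these groups for the exceptional special pieces. The theorems are proved in the ninth section, and the tenth treats intersections of packets.

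\section{Notation and generalities}

\subsection{Representations and orbits}
Let $\hat T\subset\hat G$ be a maximal torus and $W$ the Weyl group. For $\lambda,\lambda'\in\operatorname{Lie}\hat T$ with $\lambda-\lambda'\in X_*(\hat T)$, let $X(\lambda,\lambda')$ be the principal series and $\bar X(\lambda,\lambda')$ its Langlands subquotient. We view them as Harish-Chandra bimodules over $U(\fg)$, with left and right infinitesimal characters $\lambda$ and $\lambda'$. Parabolic induction is normalized.

For a nilpotent element $e\in\hat\fg$, let $d(e)\subset\fg$ be the dual special orbit \cite{BV}. The fibres of $d$ are the special pieces. If $e$ lies in the Lie algebra of a Levi subgroup $\hat L$, then $d(e)$ is induced from $d_L(e)$. In the Springer correspondence, the regular orbit gives the trivial representation. We use the standard tables of nilpotent orbits, centralizers and Springer representations \cite{Ca,LT}.

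\subsection{Restriction to $W$-algebras}
Let $x$ lie in a nilpotent orbit $\cO\subset\fg$. Let $R$ be its reductive centralizer, $A=R/R^\circ Z(G)$, and $\cW$ the finite $W$-algebra. Losev \cite[Theorem 1.3.1]{Lo1} constructs an exact monoidal functor $Z\mapsto Z_\dagger$ from Harish-Chandra bimodules to $R$-equivariant $\cW$-bimodules. On associated graded modules it is restriction to the Slodowy slice.

Call $Z$ \emph{small} if its associated variety lies in $\bar\cO\setminus\cO$. If $Z$ has associated variety in $\bar\cO$, then $\dim Z_\dagger$ is its multiplicity along $\cO$. The functor embeds the category of such bimodules, modulo the small ones, as a full subcategory closed under subquotients. Since it is monoidal, translation functors act on $\cW$-modules, compatibly with $\dagger$ and with $R$.

\section{Arthur parameters and packets}

\subsection{Definitions}
Let $(e,h,f)$ be the $\mathfrak{sl}_2$-triple of $\psi$. On $\C^\times$ write $\psi(z)=z^a\bar z^b$, where $a+b$ is imaginary. Put
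\[\nu=a-b,\qquad\lambda=a+h/2,\qquad\lambda'=b+h/2,\qquad\pi_\psi=\bar X(\lambda,\lambda').\]
Let $H$ be the connected centralizer of $\exp(2\pi i\lambda)$, and let $Q,Q'\subset H$ be the parabolic subgroups defined by $\lambda,\lambda'$. The component of the geometric parameter space of \cite{ABV} that contains $\psi$ is equivalent to $H/Q\times H/Q'$ with its $H$-action. The stabilizers are connected, and the orbit $C_\pi$ of $(Q,wQ')$, $w\in W_H$, corresponds to $\pi=\bar X(\lambda,w\lambda')$.

The element $e$ is a generic conormal vector at $(Q,Q')$. The microlocal stalk of $IC(C_\pi)$ at this vector is a representation $\rho_\psi(\pi)$ of $A(\psi)$. Set
\[X_{\psi,\eta}=\bigoplus_\pi\Hom_{A(\psi)}(\eta,\rho_\psi(\pi))\otimes\pi,\qquad
\Theta_\psi(s)=\sum_\pi\epsilon(\pi)\tr(s,\rho_\psi(\pi))\,\pi,\]
where $\epsilon(\pi)=(-1)^{\dim C_\pi-\dim C_{\pi_\psi}}$. We use three properties.
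\begin{enumerate}
\item[(A1)] The representation $\rho_\psi(\pi_\psi)$ is trivial, $\pi_\psi$ is the member of $\Pi(\psi)$ with the smallest orbit, and $\pi_\psi$ determines $\psi$ up to conjugacy.
\item[(A2)] Let $s$ be an element of finite order centralizing $\psi$, and let $G_s$ have dual group $Z_{\hat G}(s)^\circ$. Then $\Theta_\psi(s)$ is the transfer of $\Theta^{G_s}_\psi(1)$ \cite[Theorem 26.25]{ABV}. Transfer sends a principal series to the principal series with the same parameters.
\item[(A3)] If a Levi subgroup $\hat M$ contains $s$ and the image of $\psi$, then $\Theta_\psi(s)=\Ind_M^G\Theta_\psi^M(s)$.
\end{enumerate}
Property (A3) follows from (A2) on multiplying $s$ by a generic element of finite order of $Z(\hat M)^\circ$; compare \cite[Theorem 1.0.6]{AIMV}.

\subsection{Reduction to integral parameters}\label{red}
The centre of $H$ acts trivially on the sheaves above, and $A(\psi)$ maps onto the corresponding group for $H_{ad}$. The geometry is a product over the simple factors of $H_{ad}$. Hence $\rho_\psi$ is the external tensor product of the $\rho_{\psi_i}$, where the \emph{components} $\psi_i$ are the projections of $\psi$ to these factors.

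The element $a+b$ is central in $\operatorname{Lie}H$, since the roots of $H$ take values on it that are both real and imaginary. So it suffices to treat the \emph{integral case}: $\hat G$ is simple and adjoint, and $\psi$ is given by a pair $(e,\nu)$, where $\nu$ centralizes $(e,h,f)$ and $h+\nu\in2X_*(\hat T)$.

In this case $e$ is even in $\hat L=Z_{\hat G}(\nu)$. Let $\bar A(\psi)$ be Lusztig's canonical quotient for $e$ in $\hat L$. In general put $\bar A(\psi)=\prod_i\bar A(\psi_i)$. This is a quotient of $A(\psi)$.

\section{Statement of the results}

\subsection{Raising, and exceptional parameters}
Let $\psi=(e,\nu)$ be integral. Suppose that $(e',h',f')$ is a triple commuting with $(e,h,f)$, and that $\nu^+=\nu-h'$ centralizes both triples. Then $\psi^+=(e+e',\nu^+)$ is an integral parameter with the same infinitesimal character. If moreover $d(e+e')=d(e)$, we say that $\psi$ \emph{raises} to $\psi^+$.

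Each row of the following table is a special piece. Its orbits $e_\mu$ are indexed by the partitions $\mu$ of $n$, listed in increasing lexicographic order, from $(1^n)$ to $(n)$. The first orbit is even and has Lusztig quotient $\fS_n$.
\begin{equation}\label{table}
\begin{array}{c|c|l}
\text{type}&n&\text{orbits }e_\mu\\\hline
G_2&3&G_2(a_1),\ \tilde A_1,\ A_1\\
E_6,E_7,E_8&3&D_4(a_1),\ A_3{+}A_1,\ 2A_2{+}A_1\quad\text{(taken inside $E_6$)}\\
E_7&3&E_7(a_5),\ D_6(a_2),\ A_5{+}A_1\\
E_8&3&E_8(b_5),\ E_7(a_2),\ E_6{+}A_1\\
F_4&4&F_4(a_3),\ C_3(a_1),\ B_2,\ \tilde A_2{+}A_1,\ A_2{+}\tilde A_1\\
E_8&5&E_8(a_7),\ E_7(a_5),\ D_6(a_2),\ E_6(a_3){+}A_1,\\
&&A_5{+}A_1,\ D_5(a_1){+}A_2,\ A_4{+}A_3
\end{array}
\end{equation}
For each part $m\ge2$ of $\mu$, the reductive centralizer of $e_\mu$ has a factor $\mathfrak{sl}_2$ of Dynkin index $\binom m2$. Adding a non-zero nilpotent element of this factor to $e_\mu$ breaks the part $m$ into ones; the resulting orbit is recognized by its Dynkin index (see \cite{LT,FJLS}). Let $h'_\mu$ be the neutral element of the diagonal $\mathfrak{sl}_2$ in the product of these factors.

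\begin{defi}\label{exc}
An integral parameter $\psi^+=(e^+,\nu^+)$ is \emph{basic} if $Z_{\hat G}(\nu^+)$ has a simple factor in which the component of $e^+$ is the first orbit of a row of \eqref{table}. We exclude one case: $\hat G=E_8$, $e^+=E_7(a_5)$, and $\nu^+$ a coroot.

For $\psi^+$ basic and $\mu\vdash n$, define $\psi_\mu$ by replacing this component by $e_\mu$, and $\nu^+$ by $\nu^++h'_\mu$. Thus $\psi_\mu$ raises to $\psi^+=\psi_{(1^n)}$. The \emph{exceptional} parameters are the $\psi_\mu$ with $\mu\ne(1^n),(n)$.
\end{defi}

The excluded parameter is itself exceptional: it is $\psi_{(2,1^3)}$ for the last row.

\subsection{The theorems}

\begin{thm}\label{main}
Let $G$ be any complex connected reductive group and $\psi$ any Arthur parameter. Let $L$ be the Levi subgroup dual to the centralizer of $\psi(\C^\times)$.
\begin{enumerate}
\item[(i)] $X_{\psi,\eta}\neq0$ if and only if $\eta$ factors through $\bar A(\psi)$. In that case $X^L_{\psi,\eta}$ is irreducible and $X_{\psi,\eta}\simeq\Ind_L^GX^L_{\psi,\eta}$.
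\item[(ii)] If no component of $\psi$ is exceptional, the $X_{\psi,\eta}$, $\eta\in\Irr\bar A(\psi)$, are irreducible and pairwise inequivalent. Otherwise $X_{\psi,1}$ is reducible.
\item[(iii)] Every $X_{\psi,\eta}$ is multiplicity free.
\end{enumerate}
\end{thm}

Let $\fS_\mu\subset\fS_n$ be the Young subgroup, $N_\mu$ its normalizer, and $V_\mu$ the irreducible representation, with $V_{(n)}$ trivial. The space $V_\kappa^{\fS_\mu}$ has dimension the Kostka number $K_{\kappa\mu}$.

\begin{thm}\label{dec}
Let $\psi^+$ be basic, and put $\pi_\kappa=\pi_{\psi_\kappa}$. Then $\Pi(\psi^+)=\{\pi_\kappa:\kappa\vdash n\}$. For $\mu\ne(1^n)$ we have $\bar A(\psi_\mu)\simeq N_\mu/\fS_\mu$ and
\[\rho_{\psi_\mu}(\pi_\kappa)\simeq\Hom\big(V_\mu^{\fS_\mu},V_\kappa^{\fS_\mu}\big),\]
and $\Pi(\psi_\mu)$ has no other members.
\end{thm}

Explicitly, the representations $X_{\psi_\mu,\eta}$ for exceptional parameters are as follows.
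\begin{equation}\label{list}
{\small\begin{array}{c|l|l|l}
\mu&\eta=1&\eta=\sgn&\dim\eta=2\\\hline
21&\pi_{21}+\pi_3&&\\
211&\pi_{211}+\pi_{31}&\pi_{22}+\pi_{31}+\pi_4&\\
22&\pi_{22}+\pi_4&\pi_{31}&\\
31&\pi_{31}+\pi_4&&\\
2111&\pi_{2111}+\pi_{311}&\pi_{32}+\pi_{41}+\pi_5&\pi_{221}+\pi_{311}+\pi_{32}+\pi_{41}\\
221&\pi_{221}+\pi_{32}+\pi_{41}+\pi_5&\pi_{311}+\pi_{32}+\pi_{41}&\\
311&\pi_{311}+\pi_{41}&\pi_{32}+\pi_{41}+\pi_5&\\
32&\pi_{32}+\pi_{41}+\pi_5&&\\
41&\pi_{41}+\pi_5&&
\end{array}}
\end{equation}

\section{Identification of the unipotent packets}

Assume that $\nu=0$ and that $e$ is even. Put $\lambda=h/2$ and $\cO=d(e)$. For $\sigma\in\Irr W$ let
\[R_\sigma=|W_\lambda|^{-1}\sum_{w\in W}\tr\sigma(w)\,X(\lambda,w\lambda).\]
Those $R_\sigma$ for which $\sigma^{W_\lambda}\ne0$ are linearly independent.

We recall the results of \cite{BV}. The smallest associated variety at infinitesimal character $(\lambda,\lambda)$ is $\bar\cO$. The irreducible representations with this associated variety are indexed as $Y_\tau$, $\tau\in\Irr\bar A(\cO)$, where $\bar A(\cO)\simeq\bar A(\psi)$ and $Y_1$ is spherical. To each conjugacy class $c$ of $\bar A(\cO)$ corresponds some $\sigma_c\in\Irr W$, with $\sigma_1$ the Springer representation of $\cO$, such that
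\begin{equation}\label{BV}
R_{\sigma_c}=\sum_\tau\tr\tau(c)\,Y_\tau.
\end{equation}
For classical groups, the next proposition is the counterpart of \cite[Theorem 10.1]{MR}; see also \cite[\S12]{BV} and \cite[Chapter 27]{ABV}.

\begin{prop}\label{unip}
The signs $\epsilon$ are $1$ on $\Pi(\psi)$, and $X_{\psi,\eta}=0$ unless $\eta$ factors through $\bar A(\psi)$. There is a bijection $\eta\mapsto\tau$ from $\Irr\bar A(\psi)$ to $\Irr\bar A(\cO)$, preserving dimensions and the trivial representation, such that $X_{\psi,\eta}=Y_\tau$.
\end{prop}

\begin{proof}
Let $p$ be the averaging idempotent of $W_\lambda$. Identify the span of the $X(\lambda,w\lambda)$ with $p\C[W]p$. Let $E_e$ be the top cohomology of the Springer fibre of $e$, tensored with the sign character. Since $e$ is even, its invariants under the component group form $\sigma_1$. By \cite{BM}, the invariants in $E_e$ of the Weyl group of a parabolic subgroup have a basis indexed by certain components of the variety of its conjugates that have $e$ in their nilradical. For the Jacobson--Morozov parabolic $Q$, this variety is the single point $Q$. So $E_e^{W_\lambda}=\sigma_1^{W_\lambda}$ is a line.

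By definition, $\Theta_\psi(1)$ is the linear form on invariant constructible functions on $\hat G/Q\times\hat G/Q$ which gives the multiplicity of the conormal bundle of the diagonal. The characteristic cycle map is equivariant for the Springer action of $W\times W$ \cite{Ta}. All conormal bundles here lie over the closure of the orbit of $e$, and that of the diagonal dominates it. Hence the form vanishes on the isotypic components that do not occur in $E_e$. It is therefore proportional to $R_{\sigma_1}$. Comparing the coefficients of $X(\lambda,\lambda)$ gives $\Theta_\psi(1)=R_{\sigma_1}$. By \eqref{BV}, the packet consists of the $Y_\tau$, and $\epsilon=1$.

Let $s\in\hat T$ have finite order and centralize $\psi$. Let $W_s$ be the Weyl group of $G_s$, and $\sigma^s$ the analogue of $\sigma_1$ for $G_s$. If $\sigma^s$ has a vector fixed by $W_s\cap wW_\lambda w^{-1}$, then a $\hat G_s$-conjugate of $wQw^{-1}$ has $e$ in its nilradical. This conjugate is $Q$, so $w\in W_sW_\lambda$. By Mackey's formula, exactly one constituent $\sigma(s)$ of $\Ind_{W_s}^W\sigma^s$ has $W_\lambda$-fixed vectors, and they form a line. By (A2) and the preceding paragraph, $\Theta_\psi(s)$ is proportional to $R_{\sigma(s)}$. The coefficients of $X(\lambda,\lambda)$ again show that they are equal.

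The representation $\sigma(s)$ is the truncated induction of $\sigma^s$. Indeed, the latter is generated by a Goldie rank polynomial for $G_s$ that does not vanish at $\lambda$. So $\sigma(s)$ is the Springer representation of the Sommers dual of $(e,s)$ \cite{So}. By \cite[Theorem 1]{Ac}, $\sigma(s)=\sigma(s')$ if and only if $s$ and $s'$ have conjugate images in $\bar A(\psi)$.

Since $\Theta_\psi(s)$ lies in the span of the $Y_\tau$, we have $\sigma(s)=\sigma_{c(s)}$. The map $c$ is an injection, hence a bijection, between the conjugacy classes of two isomorphic groups, and $c(1)=1$. By \eqref{BV}, the character of $\rho_\psi(Y_\tau)$ is $\tr\tau\circ c$. Identify the two groups. Composition with $c$ has finite order and sends characters to characters. So it permutes the irreducible characters.
\end{proof}

\section{Reduction to finite groups}

In Sections 6 to 8, $\psi=(e,\nu)$ is integral and $\nu$ is dominant. Put $\hat L=Z_{\hat G}(\nu)$, $\cO_L=d_L(e)$ and $\cO=d(e)$.

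\subsection{Induced bimodules}
By \cite[Chapters 6 and 9]{LMBM}, there is a Galois cover $\tilde\cO_L\to\cO_L$, with group $\Gamma$, whose canonical quantization $B$ has the following property: the $\Hom_\Gamma(\rho,B)$, $\rho\in\Irr\Gamma$, are exactly the representations $Y_\tau$ of $L$. The multiplicity of $\Hom_\Gamma(\rho,B)$ is $\dim\rho$.

In a coherent family, multiplicity is a polynomial transforming by $\sigma_1$. So it vanishes on $R_{\sigma_c}$ for $c\ne1$, and $Y_\tau$ has multiplicity $\dim\tau$. Proposition \ref{unip} thus identifies $\Irr\Gamma$ with $\Irr\bar A(\psi)$, preserving dimensions and the trivial representation. Write $B_\eta=\Hom_\Gamma(\eta,B)$.

Let $t,t'$ be $W_L$-invariant weights with $t-t'$ integral, and let $\C_{t,t'}$ be the corresponding character of $L$. Put $I_\eta(t,t')=\Ind_L^G(B_\eta\otimes\C_{t,t'})$. By (A3),
\[\Theta_\psi(s)=\sum_\eta\tr\eta(s)\,I_\eta(\nu/2,-\nu/2).\]
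The case $s=1$ shows that $\epsilon=1$ on $\Pi(\psi)$. Hence, in the Grothendieck group,
\begin{equation}\label{XI}
X_{\psi,\eta}=I_\eta(\nu/2,-\nu/2).
\end{equation}

Choose $P=LN$ so that the line bundle $\cL_\xi$ on $G/P$ has sections when $\xi$ is dominant. Let $Y=G\times^P(\operatorname{Spec}\C[\tilde\cO_L]\times\mathfrak n)$, and take $x\in\cO\cap(\cO_L+\mathfrak n)$. The open orbit $\tilde\cO$ of $Y$ is a cover of $\cO$, with fibre $A/K$ over $x$. Here
\[K'=\text{the image of $Z_P(x)$ in $A$},\qquad K=\ker(K'\twoheadrightarrow\Gamma).\]

Quantum Hamiltonian reduction gives bimodules $\cB(t,t')$ with an action of $\Gamma$ (see \cite{Vo} and \cite[\S10.2]{LMBM}). They are the global sections of filtered sheaves on $G/P$ quantizing the line bundles $\cL_{t-t'}$ on $Y$. When $B=\C$, they are the usual bimodules of twisted differential operators. They have the following properties.
\begin{enumerate}
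\item[(B1)] There are filtered associative products $\cB(t,t')\otimes\cB(t',t'')\to\cB(t,t'')$. The inclusion $\gr\cB(t,t')\subset H^0(Y,\cL_{t-t'})$ respects products and is an equality over $\cO$. The lowest term of the filtration is $H^0(G/P,\cL_{t-t'})$, and $\gr\cB(t,t)=\C[\tilde\cO]$.
\item[(B2)] Modulo small bimodules, $\Hom_\Gamma(\eta,\cB(t,t'))$ has the same class as $I_\eta(t,t')$.
\end{enumerate}
For (B2), the Euler characteristic of the sheaf is cohomological induction, which for a complex group agrees with ordinary induction in the Grothendieck group. The higher cohomology is small because $Y$ is finite over $\cO$.

By (B1), $\gr\cB(t,t)_\dagger=\C[A/K]$ is concentrated in degree $0$. So $\cB(t,t)_\dagger=\C[A/K]$, and the map from $\cW$ is given by characters $y_a(t)$, $a\in A/K$. They are permuted by $A$ and depend only on $aK'$. Likewise, $\cB(t,t')_\dagger$ is the sum of the fibres of $\cL_{t-t'}$ at the points $a$. On the fibre at $a$, the algebra $\cW$ acts by $y_a(t)$ on the left and by $y_a(t')$ on the right. Put
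\[S=\text{the stabilizer of $y_1(\nu/2)$ in $A$},\qquad\text{so that}\qquad K\subset K'\subset S.\]

The bimodules $\cB(t,t')$ and the group $K$ make sense for any Levi subgroup $\hat L$ in which $e$ is even. By (A3), $\Ind_L^GB$ has class $\Theta_{(e,0)}(1)$. Hence the permutation representation $\C[A/K]$ depends only on $e$. When $A=\fS_n$ with $n\le5$, this representation determines $K$ up to conjugacy, and we write $K(e)$.

\subsection{Translation and irreducibility}

\begin{lem}\label{trans}
Let $t$ be a real $W_L$-invariant weight and $\xi$ a character of $L$, both dominant or both antidominant. Left translation from $h/2+t+\xi$ to $h/2+t$ sends the class of $I_\eta(t+\xi,t')$ to that of $I_\eta(t,t')$. It sends each $y_a(t+\xi)$ to a module of dimension one. The same holds on the right.
\end{lem}

\begin{proof}
Take the dominant case, and let $F$ have lowest weight $-\xi$. The tensor product with $F$ is induced from $F\otimes B_\eta\otimes\C_{t+\xi,t'}$. A constituent of the latter has left infinitesimal character $\lambda_1+t+\delta$. Here $\lambda_1$ is in the span of the roots of $L$, and $\delta$ is the central projection of a sum of positive roots. Special unipotent representations are weakly unipotent \cite[\S5]{BV}, so $|\lambda_1|\ge|h/2|$. Also $\langle t,\delta\rangle\ge0$. The norm can therefore equal $|h/2+t|$ only if $\delta=0$, that is, only for the lowest weight space of $F$.

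The second assertion follows, because the multiplicity of $I_\eta(t,t')$ does not depend on $t$, and the $y_a(t+\xi)$ are conjugate.
\end{proof}

\begin{prop}\label{fin}
\begin{enumerate}
\item[(a)] Every member of $\Pi(\psi)$ has associated variety $\bar\cO$. As a representation of $R$, $(X_{\psi,\eta})_\dagger$ is induced from $\chi\otimes\eta$, for a fixed character $\chi$ of the preimage of $K'$.
\item[(b)] If $S=K'$, the non-zero $X_{\psi,\eta}$ are irreducible and pairwise inequivalent.
\item[(c)] If two packets meet, their characters $y_1(\nu/2)$ are conjugate under $A$, and so are their groups $S$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T=\nu/2+\xi$ with $\xi$ very dominant. For each root outside $L$, the two parameters of $I_\eta(T,-T)$ pair with its coroot with opposite signs. So $I_\eta(T,-T)$ is irreducible, by Zhelobenko's criterion \cite[Lemma 2.3]{MR}. Translate it on both sides, to get a bimodule $Z$ with the class of $X_{\psi,\eta}$.

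By adjunction, $Z$ has no non-zero small submodule or quotient. By Lemma \ref{trans}, $Z_\dagger$ is a direct sum of one-dimensional bimodules. As $R$ is reductive, $Z$ is semisimple modulo small bimodules. Each simple summand lifts to a submodule of $Z$, which contains a simple submodule that is not small. So the quotient of $Z$ by its socle is small, hence zero. Thus $Z$ has no small constituent.

The rest of (a), and (c), now follow from \eqref{XI} and (B2). If $S=K'$, the characters $y_a(\nu/2)$, $a\in A/K'$, are distinct. The equivariant bimodules $\Hom_\Gamma(\eta,\cB(\nu/2,-\nu/2)_\dagger)$ are then simple and pairwise inequivalent. This proves (b).
\end{proof}

\section{Two reduction lemmas}

\begin{lem}\label{rig}
Let $\psi,\psi_1$ be integral parameters with the same orbit $\cO$. Let $\varphi:A/K\to A/K_1$ be an $A$-equivariant bijection that matches the characters $y_a(\nu/2)$ of $\psi$ with those of $\psi_1$. Then $\psi$ and $\psi_1$ are conjugate. If $\psi=\psi_1$, then $\varphi\in\Gamma$. In particular
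\[N_S(K)=K',\]
and $S=K'$ whenever $K$ is normal in $A$.
\end{lem}

\begin{proof}
Put $t=\nu/2$ and $D=\cB(t,t)$, and define $t_1,D_1$ similarly. A quantization of $\C[\tilde\cO]$ is recovered from its image under $\dagger$ by the right adjoint functor (\cite[\S5]{Lo2}, \cite{LMBM}). So $\varphi$ comes from a bimodule isomorphism $\phi:D\to D_1$. It is multiplicative, because $\phi_\dagger$ is and $D_1$ has no small submodule.

Any two good filtrations are equivalent, so $\deg\phi(u)\le\deg u+c$ for a constant $c$. Apply this to the powers of $u$. Since the graded algebras are domains, we get $\deg\phi(u)\le\deg u$. The same holds for $\phi^{-1}$. Thus $\phi$ is a filtered isomorphism, and $\gr\phi$ is the isomorphism of covers defined by $\varphi$.

Filtered quantizations and filtered Poisson deformations of $\C[\tilde\cO]$ are classified by the same parameter space. Graded Poisson automorphisms act on it in the same way in the two classifications \cite[Theorem 3.4 and \S3.7]{Lo2}. The Poisson deformation corresponding to $D$ is the algebra of functions on $G\times^P(\{t\}\times\operatorname{Spec}\C[\tilde\cO_L]\times\mathfrak n)$ \cite[Chapter 7]{LMBM}. Hence $\gr\phi$ also lifts to an isomorphism of these Poisson deformations. Since $\fg$ is semisimple, the lift can be taken compatible with the moment maps.

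The centralizer of $t$ is exactly $L$. So the open orbit of the deformation is $G\times^L\tilde\cO_L$, a Galois cover of $G\cdot(t+\cO_L)$ with group $\Gamma$. It follows that $(t,\cO_L)$ and $(t_1,\cO_{L_1})$ are conjugate. Even orbits are special, so $\cO_L$ determines $e$, and $\psi$ is conjugate to $\psi_1$. If $\psi=\psi_1$, the lift is a deck transformation, so it lies in $\Gamma$.

For the last assertions, take for $\varphi$ right multiplication by an element of $N_S(K)$.
\end{proof}

In classical types $A$ is abelian, so this already proves irreducibility there.

\begin{lem}\label{small}
Let $\hat M\supset\hat L$ be the standard Levi subgroup generated by the simple roots on which $\nu$ takes the value $0$ or $1$. Let $P_M\supset P$ be the corresponding parabolic subgroup. Then $S$ lies in the image of $Z_{P_M}(x)$. In particular, $S=K'$ if $\nu$ takes the value $1$ on no root, or if $\hat M$ has only factors of type $A$.
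\end{lem}

\begin{proof}
Put $t=\nu/2$. Let $\xi$ be the sum of the fundamental weights attached to the simple roots outside $\hat M$. Then $t-\xi$ is dominant. Let $Z\subset\cB(t,t-\xi)$ be the sub-bimodule generated by $F=H^0(G/P,\cL_\xi)$.

Let $U$ be the image of $U(\fg)$ in $\cB(t,t)$, so that $U_\dagger=\C[A/S]$. Then $Z$ is a quotient of $U\otimes F$, hence of the right translate of $U$ to $h/2+t-\xi$. By Lemma \ref{trans}, $\dim Z_\dagger\le|A/S|$. So the part of $Z_\dagger$ on which $\cW$ acts on the left by $y_1(t)$ has dimension at most one.

On the other hand, $\gr Z_\dagger$ contains the restrictions to $A/K$ of the sections in $F$. Their restrictions to $S/K$ therefore span at most a line. So all the points of $S/K$ have the same image in $G/P_M\subset\mathbb P(F^*)$, which is the first assertion. The second follows because induction of orbits is birational in type $A$.
\end{proof}

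\section{The exceptional special pieces}

\begin{lem}\label{raise}
If $\psi$ raises to $\psi^+$, then $\Pi(\psi)\subset\Pi(\psi^+)$, and the two groups $S$ are conjugate.
\end{lem}

\begin{proof}
Let $\hat M=Z_{\hat G}(\nu^+)$. The two parameters have the same infinitesimal character for $M$. The orbits $d_M(e)$ and $d_M(e^+)$ induce to the same orbit, so they have the same dimension. Hence the members of $\Pi^M(\psi)$ have the smallest possible associated variety. By Proposition \ref{unip}, they belong to $\Pi^M(\psi^+)$. Now apply (A3) and Proposition \ref{fin}(c).
\end{proof}

\begin{prop}\label{pieces}
Fix a row of \eqref{table}, with $\hat G$ of that type and $\nu^+=0$. For $\psi_\mu$ we have $S=A=\fS_n$, $K=\fS_\mu$ and $K'=N_\mu$. Theorem \ref{dec} holds in this case.
\end{prop}

The covers that occur here also appear in the classification of \cite{We}. We determine them directly, since we need the character $\chi$ as well.

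\begin{proof}
For $\psi^+$ we have $\Gamma=A=\fS_n$, and $\dagger$ identifies $\Pi(\psi^+)$ with $\Irr\fS_n$. The $\pi_\mu$ are distinct and lie in $\Pi(\psi^+)$, so they exhaust it. By Lemmas \ref{raise} and \ref{rig}, $\psi_\mu$ has $S=A$ and $K'=N_A(K)$. Write $K_\mu,K'_\mu$ for these groups. Then $\Theta_\mu:=\Theta_{\psi_\mu}(1)$ is identified with $\Ind_{K_\mu}^A\chi$, where $\chi$ is a character of $K'_\mu$. We use three facts.
\begin{enumerate}
\item[(a)] If $\mu\ne(1^n)$, then $\chi$ is non-trivial on $K_\mu$, because $\Theta_\mu$ has no spherical vector.
\item[(b)] The representation $\pi_\mu$ occurs once in $\Theta_\mu$. Any other constituent $\pi_\kappa$ has a larger lowest type for the maximal compact subgroup, so $\sum\binom{\kappa_i}2>\sum\binom{\mu_i}2$.
\item[(c)] Let $L$ be the Levi subgroup of $\psi_\mu$. Suppose that $e_\kappa$ lies in $\operatorname{Lie}\hat L$ and $d_L(e_\kappa)=\cO_L$. By transitivity of the induction of covers, $K_\kappa$ is the preimage in $K'_\mu$ of the analogous group for $L$. If $e_\kappa$ is principal in the dual of the Jacobson--Morozov Levi subgroup of the even orbit $\cO_L$, the induction to $L$ is birational, and $K_\kappa=K'_\mu$.
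\end{enumerate}
We show that $K_\mu=\fS_\mu$ and $\chi|_{K_\mu}=\sgn$. For $\mu=(n)$, this follows from (c), applied to $\psi^+$, and (a).

\emph{The case $n=3$.} By (a), $K_{21}$ is neither trivial nor of order $3$. It is not $A$, since $\pi_{21}\ne\pi_3$. So it is $\fS_2$.

\emph{The case $n=4$.} The groups $\bar A(\psi_{211})$ and $\bar A(\psi_{22})$ have order $2$, because $e$ is subregular in $\hat L=C_3$ or $B_3$. By (c), $K'_{211}=K_{22}$. So $K_{211}$ has index $2$ in its normalizer, which has index $2$ in its own normalizer. This forces $K_{211}=\fS_2$ and $K_{22}=\fS_2\times\fS_2$. The only non-trivial character of the latter that extends to its normalizer is the sign.

The group $K_{31}$ is proper and self-normalizing, so it is $\fS_3$ or dihedral of order $8$. In the second case $\C[A/K_{31}]$ contains $V_{22}$. By \cite{BM}, the corresponding Springer representation, of dimension $6$, then contains the sign character of $W_L$. This representation is fixed by the diagram automorphism of $W$, which exchanges the Weyl groups $W_L$ of $\psi_{31}$ and $\psi_4$. So $\C[A/K_4]$ would contain $V_{22}$, which is false.

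\emph{The case $n=5$.} Since $\bar A(\psi_{2111})=\fS_3$, the group $K_{2111}$ is $\fS_2$ or the normal Klein subgroup of $\fS_4$. Fact (a) excludes the latter. Apply (c) and the case $n=3$ to $L=E_7$. We get $K_{32}=\fS_3\times\fS_2$ and $K_{221}=\fS_2\times\fS_2$, and $\Theta_{32}$ and $\Theta_{221}$ are induced from a character $\chi_0$ of $K_{32}$ and from its restriction. As for $n=4$, $\Theta_{221}$ is induced from the sign. Hence $\chi_0=\sgn$ and
\[\Theta_{32}=V_{11111}+V_{2111}+V_{221}.\]

Fact (c) for $L=E_6+A_1$ gives $K'_{311}=K_{32}$, and $\bar A(\psi_{311})$ has order $2$. So $\Theta_{311}$ is induced from the sum of two distinct characters of $K_{32}$. One of them is the sign, by Lemma \ref{raise}. By (b), $\Theta_{311}$ has only one constituent outside $\Theta_{32}$. This forces the other character to be $\sgn_{\fS_3}\boxtimes1$, so $K_{311}=\fS_3$.

By (b) again, $\Theta_{41}$ is $V_{2111}$ or $V_{221}$, plus possibly the sign. So $K_{41}$ has index $4$, $5$ or $6$. There is no subgroup of index $4$. A subgroup of index $6$ contains no transposition, whereas $V_{221}+\sgn$ has trace $-2$ on a transposition. Hence $K_{41}=\fS_4$.

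\emph{Conclusion.} The representation $(\pi_\mu)_\dagger\otimes\sgn$ occurs in $\Ind_{\fS_\mu}^{\fS_n}1$. So it is $V_{\kappa(\mu)}$, with $\kappa(\mu)\ge\mu$ in the dominance order. Since $\mu\mapsto\kappa(\mu)$ is a bijection, $\kappa(\mu)=\mu$. By (A1), $\pi_\mu$ occurs in $X_{\psi_\mu,1}$. Thus $\chi\otimes\sgn$ is the character of $N_\mu$ on the line $V_\mu^{\fS_\mu}$. The formula of Theorem \ref{dec} now follows from Proposition \ref{fin}(a) and Frobenius reciprocity. The groups $\Gamma$ and $\bar A(\psi_\mu)$ are $1$, $\fS_2$ or $\fS_3$, so our identification of their representations comes from an isomorphism.
\end{proof}

One more special piece of $E_8$ is needed: $D_4(a_1){+}A_1$, $A_3{+}2A_1$, $2A_2{+}2A_1$. Here $\cO=E_8(a_6)$ and $A=\fS_3$. Fact (c), for the Levi subgroup $E_6+A_1$, gives $K=1,\fS_2,\fS_3$ respectively.

\section{Proof of Theorems \ref{main} and \ref{dec}}

\subsection{Proof of Theorem \ref{dec}}
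A basic parameter satisfies $S=K'$. Indeed, either $K=1$ and Lemma \ref{rig} applies, or $e^+=E_7(a_5)$ in $E_8$ with $\nu^+$ equal to $k\ge3$ times a coroot, and Lemma \ref{small} applies.

The case $\nu^+=0$ is Proposition \ref{pieces}. Otherwise $n=3$. Apply that proposition to the exceptional factor of $\hat M=Z_{\hat G}(\nu^+)$, and induce. By Proposition \ref{fin}(b), each $\Ind_M^G\pi_\kappa^M$ is irreducible, so it equals $\pi_\kappa$. Thus $\Theta_{\psi_3}(1)=\pi_3$ and $\Theta_{\psi_{21}}(1)=\pi_{21}+\pi_3$.

It remains to see that $\bar A(\psi_{21})=1$. If $A=\fS_3$, this holds because $K=\fS_2$ is self-normalizing. In the other case $\hat L=D_6$ and $e=D_6(a_2)$, whose Lusztig quotient is trivial. \qed

\subsection{Two orbits of $E_8$}
We use the usual coordinates $\varepsilon_1,\dots,\varepsilon_8$ for $E_8\supset D_8$. Let $r\in\{1,2\}$. Let $\hat L_0$ be generated by the $D_3$ on the last three coordinates and the roots $\varepsilon_{2i-1}-\varepsilon_{2i}$, $i\le r$. Let $e$ be principal in $\hat L_0$, of type $A_3+rA_1$. Then
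\[\nu=(k_1,k_1,x_1,x_2,x_3,0,0,0)\quad(r=1),\qquad\nu=(k_1,k_1,k_2,k_2,2u,0,0,0)\quad(r=2).\]
Integrality forces $k_i$ and $u$ to be odd. If some $k_i=\pm1$, the root $\varepsilon_{2i-1}+\varepsilon_{2i}$ raises $\psi$ to a parameter with $e^+=D_4(a_1)+(r-1)A_1$.

\begin{lem}\label{poly}
If $S\ne K'$, then some $k_i$ equals $\pm1$.
\end{lem}

\begin{proof}
Here $K=K'=\fS_2$, so $S=A$. We use the bimodules $\cB(t,t')$ attached to $L_0$, for which $B=\C$. By (A3), the hypothesis says that the three characters $y_a(\nu/2)$ coincide. Put $\rho_0=h/2$ and $\lambda=\rho_0+\nu/2$. Let $W_0$ and $\Phi_0^+$ be the Weyl group and the positive roots of $L_0$.

Fix $T$ very dominant, with $\rho_0+T$ integral. The $y_a(T)$ are distinct, by Lemma \ref{small}. For $\gamma$ integral, consider $\sum_{w\in W_0}\sgn(w)X(w\gamma,\rho_0+T)$. It is zero or, up to sign, induced from a finite-dimensional representation of $L_0$, and then it is a subquotient of a left translate of $I_1(T,T)$. Its image under $\dagger$ therefore has the form $\sum_aY_a(\gamma)\boxtimes y_a(T)$. Each $Y_a$ is a coherent family of virtual finite-dimensional $\cW$-modules. The group $A$ permutes these families, $W_0$ acts on each by the sign, and $Y_a(\rho_0+t)=y_a(t)$.

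Let $w\in W$ preserve $\Phi_0^+$. Then $I_1(wT,wT)$ and $I_1(T,T)$ have the same class, so $y_a(wT)=y_b(T)$ for some $b$. Comparing stabilizers gives $b=a$. A coherent family is determined by its value at a regular weight, so $w$ fixes $Y_a$.

For $a\ne b$, the family $Y_a-Y_b$ is non-zero and vanishes at $\lambda$. By translation out of the walls, its average over $W_\lambda$ is zero. The space of coherent families embeds, $W\times A$-equivariantly, in the top cohomology of the Springer fibre of $x$ (\cite{Do}; see \cite{LO}). So $Y_a-Y_b$ has a non-zero image $v$ in the Springer representation attached to the two-dimensional representation of $A$. This is $\phi_{1008,9}$ for $\cO=E_8(b_5)$, and $\phi_{1575,10}$ for $\cO=E_8(a_6)$. In both cases it is realized by harmonic polynomials of degree $|\Phi_0^+|+2$. Hence
\[v=q\prod_{\alpha\in\Phi_0^+}\alpha,\qquad q(\lambda)=0,\]
where $q\ne0$ is a quadratic form invariant under the normalizer of $W_0$.

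By invariance, $q$ is $c_1$ times the squared norm on the span of $A_3$, plus $c_2$ times the squared norm on the span of $rA_1$, plus a form $q_0$ on the centre. Moreover $q_0(\nu/2)=a\sum k_i^2+bN$, where $N=\sum x_j^2$ or $N=u^2$. Thus
\[q(\lambda)=5c_1+\tfrac r2c_2+a\sum k_i^2+bN.\]
The form $q$ does not depend on $\nu$, so this expression vanishes at all exceptional parameters with this $e$. For $r=1$ these include $k_1=1$ with both $N=0$ and $N\ne0$. For $r=2$ they include $(k_1,k_2,u)=(1,m,m)$ for every odd $m$, since $(0,0,1,1,2,0,0,0)$ has centralizer $E_6+A_1$. Therefore
\[q(\lambda)=a(k_1^2-1)\quad(r=1),\qquad q(\lambda)=a(k_1^2+k_2^2-u^2-1)\quad(r=2).\]
Suppose $a=0$. Then $q_0=0$ and $10c_1+rc_2=0$, while harmonicity of $v$ gives $30c_1+6rc_2=0$. So $q=0$, a contradiction. This settles the case $r=1$.

For $r=2$, suppose that $k_1,k_2\ge3$ and $u>0$. The relation $u^2=k_1^2+k_2^2-1$ gives $\max k_i<u<k_1+k_2-1$. The odd values of $\nu$ on roots are $\pm k_i$, $\pm u$, $\pm2u\pm k_i$ and $\pm u\pm k_1\pm k_2$. None of them is $1$, which contradicts Lemma \ref{small}.
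\end{proof}

\subsection{Proof of Theorem \ref{main}}
In the Grothendieck group, assertion (i) follows from \S\ref{red}, Proposition \ref{unip}, \eqref{XI} and (A3). The inducing representation is unitary \cite{DM}, so the induced one is semisimple, and (i) holds. Theorem \ref{dec} and the list \eqref{list} give (ii) and (iii) for exceptional parameters.

It remains to take an integral $\psi$ whose non-zero $X_{\psi,\eta}$ are not irreducible and pairwise inequivalent, and to show that $\psi$ is exceptional. By Proposition \ref{fin}, $S\ne K'$. By Lemma \ref{rig}, $K$ is not normal in $A$.

The group $A$ is non-abelian only when $e$ lies in one of the special pieces of Section 8, or is one of the orbits $E_8(a_6)$, $D_4(a_1){+}A_2$, $A_3{+}A_2{+}A_1$ of $E_8$. The first two of these are even, so $K(e)$ is normal (take $L=G$). The third is principal in the dual of the Jacobson--Morozov Levi subgroup of $E_8(b_6)$, so $K=A$. Hence $e=e_\mu$ with $\mu\ne(1^n),(n)$, or $e=A_3{+}2A_1$ in $E_8$. There are five cases.

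\smallskip
(1) \emph{The centralizer of $e$ has rank one.} By Lemma \ref{small}, $\nu$ is a primitive cocharacter of a maximal torus of this centralizer. So is $h'_\mu$, since $\psi_\mu$ also has $S\ne K'$. Hence $\psi=\psi_\mu$.

\smallskip
(2) \emph{$e=B_2$ in $F_4$, or $e=D_6(a_2)$ in $E_8$.} The centralizer has type $2A_1$. Write $\nu=(k_1,k_2)$ in terms of its two coroots, with $k_i$ odd and positive. The odd values of $\nu$ on roots are $\pm k_1,\pm k_2$. By Lemma \ref{small}, we may assume $k_1=1$.

In $E_8$, $\psi$ is then exceptional: it is $\psi_{221}$ if $k_2=1$, and it is $\psi_{21}$ for the basic parameter $(E_7(a_5),k_2)$ otherwise. In $F_4$, $\psi=\psi_{22}$ if $k_2=1$. If $k_2\ge3$, then $\psi$ raises to $(C_3(a_1),k_2)$, for which $|S|=|K'|=4$. This gives $S=K$ for $\psi$, a contradiction.

\smallskip
(3) \emph{$e=A_5{+}A_1$ in $E_8$.} Write $\nu=(k,l)$, with $k,l$ odd and positive, for the factors of Dynkin index $3$ and $1$. Restricting to $A_5+A_2+A_1$, we see that the non-zero values of $\nu$ on roots are among
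\[\pm k,\quad\pm2k,\quad\pm3k,\quad\pm l,\quad\pm2l,\quad\pm k\pm l,\quad\pm2k\pm l.\]
If $k=l=1$, then $\psi=\psi_{32}$. If exactly one of $k,l$ is $1$, then $\psi$ raises to $(E_7(a_5),l)$ or to $(E_6(a_3){+}A_1,k)$. Then $|S|=12=|K|$, a contradiction. If $k,l\ge3$, the value $1$ requires $2k-l=\pm1$. The Levi subgroup $\hat M$ of Lemma \ref{small} is then $A_6+A_1$, again a contradiction.

\smallskip
(4) \emph{$e=A_3{+}A_1$ or $A_3{+}2A_1$ in $E_8$.} By Lemma \ref{poly}, $\psi$ raises to a parameter $\psi^+$ with $K=1$ and $S=\fS_3$. By Lemma \ref{rig}, $\bar A(\psi^+)$ has order $6$, so $Z_{\hat G}(\nu^+)$ has an exceptional factor. The component of $e^+$ in it is even, hence is $D_4(a_1)$. So $\psi^+$ is basic. Since $\pi_\psi\in\Pi(\psi^+)$, Theorem \ref{dec} and (A1) give $\psi=\psi_{21}$.

\smallskip
(5) \emph{$e=A_3{+}A_1$ in $E_6$ or $E_7$.} Here $\bar A(\psi)=1$, so $X_{\psi,1}$ is reducible. View the root system as a Levi subsystem of $E_8$, and lift $\lambda$ to a cocharacter $\tilde\lambda$ of $E_8$. By (A3), the integral parameter $(e,2\tilde\lambda-h)$ also gives a reducible representation. By Lemma \ref{poly}, $k_1=\pm1$. The root that effects the raising lies in $E_6$. So $\psi$ raises, and we conclude as in (4). \qed

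\section{A complement: intersections of packets}

Call $\psi$ \emph{maximal} if $\Pi(\psi)$ is not strictly contained in another Arthur packet. The following extends \cite[Theorem 12.5]{MR} to all complex groups.

\begin{thm}\label{inter}
Let $G$ be a complex connected reductive group. Two Arthur packets that meet are contained in a third. The map $(\psi,\eta)\mapsto X_{\psi,\eta}$ is a bijection from the conjugacy classes of pairs with $\psi$ maximal and $\eta\in\Irr\bar A(\psi)$ onto the set of irreducible representations of Arthur type.
\end{thm}

\begin{proof}
A packet determines its parameter, by (A1). A maximal parameter has no exceptional component, by Theorem \ref{dec}. So the second assertion follows from the first and Theorem \ref{main}.

Two packets that meet belong to the same component of the geometric parameter space. By \S\ref{red}, we may assume that their parameters $\psi,\psi_1$ are integral. By Theorem \ref{dec}, we may assume that they are not exceptional. We may also assume that neither packet is a singleton, which disposes of type $A$.

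In types $B$, $C$, $D$, the parameters lift to the dual of a symplectic or special orthogonal group. By (A3) and Proposition \ref{unip}, the packets are those of \cite{MR}, and we apply \cite[Theorem 12.5]{MR}. There is no ambiguity in type $D$, since the members of a packet that is not a singleton are invariant under $\mathrm O_{2n}$ \cite[Proposition 12.1]{MR}.

In exceptional types, we have $\bar A\ne1$ for both parameters, so cases (1)--(4) above show that $S=K'$ for both. By Proposition \ref{fin}(c), we may assume that they have the same character $y_1$ and the same group $S$. Then $K$ and $K_1$ are proper normal subgroups of $S$. If $K=K_1$, the parameters are conjugate, by Lemma \ref{rig}. This is always so when $|A|\le6$: the group $K$ is trivial, or $\cO=E_8(b_6)$ and both orbits are $D_4(a_1){+}A_2$.

Let $A=\fS_4$ or $\fS_5$, and $e=e_\mu$. Since $\bar A(\psi)\ne1$, the cocharacter $\nu$ is a multiple of $h'_\mu$, and $S=N_\mu$. For a given $\mu$, the infinitesimal character therefore determines $\psi$. The group $N_\mu$ determines $\mu$, except when the parameters are $(E_7(a_5),l)$ and $(E_6(a_3){+}A_1,k)$ with $k,l\ge3$. These are obtained by raising from the parameters $(A_5{+}A_1,(1,l))$ and $(A_5{+}A_1,(k,1))$. The latter would have conjugate characters $y_1$, and both have $K=S$. By Lemma \ref{rig} they would be conjugate, which is false.
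\end{proof}

\end{document}
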